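# Arak's inequality with optimal rank dependence, and inverse Littlewood–Offord theorems down to exponentially small probabilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Götze, Eliseeva and Zaitsev derived inverse Littlewood–Offord theorems from an inequality of Arak. We replace the factor $(r+1)^{5r/2}$ in that inequality by the optimal $(r+1)^{(r+1)/2}$, and we prove the inequality in $\mathbb R^d$ with constants independent of $d$. The underlying inverse theorem extends the optimal volume bound of Nguyen and Vu from probabilities $n^{-O(1)}$ to probabilities $e^{-cn}$. We also show that if a random subset sum has an atom of mass $\rho$, then there are at most $\rho^{-C}$ distinct subset sums. This is the order conjectured by Jain, Sah and Sawhney.

## 1. Introduction

The letters $C,c$ denote positive absolute constants, which may change from line to line. They never depend on the dimension $d$.

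For a random vector $S$ in $\mathbb R^d$ and $\tau\ge0$, put
$$Q(S,\tau)=\sup_x\mathbb P(|S-x|\le\tau/2),$$
where $|\cdot|$ is the Euclidean norm. Let $[K]_\tau$ be the closed $\tau$-neighbourhood of a set $K$.

A *convex progression of rank* $\ell\ge0$ is a set presented as $K=g(\mathbb Z^\ell\cap\mathcal B)$, where $g:\mathbb R^\ell\to\mathbb R^d$ is linear and $\mathcal B$ is a symmetric convex body. Its *volume* is $\operatorname{Vol}K=\#(\mathbb Z^\ell\cap\mathcal B)$. It is *ellipsoidal* if $\mathcal B$ is an ellipsoid, a *GAP* if $\mathcal B$ is a coordinate box, and *proper* if $\#K=\operatorname{Vol}K$.

For a finite measure $M$, let $\beta_{r,m}(M,\tau)$ be the infimum of $M(\mathbb R^d\setminus[K]_\tau)$ over convex progressions of rank at most $r$ and volume at most $m$.

In the Littlewood–Offord problem, $S_a=\sum_{i=1}^nX_ia_i$ with $a_i\in\mathbb R^d$ and i.i.d. real $X_i$, and $q=Q(S_a,\tau)$.

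### Known results

**Arak's inequality.** Let $S$ be a compound Poisson variable on $\mathbb R$ with Lévy measure $M$, and let $\beta=\beta_{r,m}(M,\tau)$. Arak [1, 2] proved
$$Q(S,\tau)\le C^{r+1}\Big(\frac1{m\sqrt\beta}+\frac{(r+1)^{5r/2}}{\beta^{(r+1)/2}}\Big).\tag{1}$$

From (1), Götze, Eliseeva and Zaitsev deduced their main inverse theorem [5, Theorems 2 and 3]. In its basic form, $d=1$, $q\ge n^{-A}$ and $n'\ge n^\alpha$. Then all but $n'$ coefficients are $\tau$-close to a convex progression of bounded rank and volume $\max\{1,O(q^{-1}n'^{-1/2})\}$. Higher dimensions are treated one coordinate at a time.

The later refinements [6] also rest on (1). For $\beta\ge1$, the second term of (1) is at least $\exp(-C\beta^{1/5})$ for every $r$. So (1) gives nothing when $q<\exp(-Cn^{1/5})$.

**The Nguyen–Vu theorem.** Sharpening work of Tao and Vu [15], Nguyen and Vu [11] treated $q\ge n^{-A}$ and $n'\ge n^\alpha$. For $\tau=0$ they obtained a proper GAP of bounded rank $\ell$ and volume $O(q^{-1}n'^{-\ell/2})$, which is optimal. For $\tau>0$ they obtained volume $O(q^{-1}n'^{(d-\ell)/2})$, with $\ell\ge d$, at distance $O(\tau\sqrt{\log n/n'})$. They note that the constant in their main tool is triply exponential in the growth exponent, and that the method does not seem to go beyond polynomial growth.

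For smaller $q$, the least common denominator method [13] and the counting method [3] give information of a different kind.

**Cubes.** Put $K_1(u)=\{\sum_jn_ju_j:n_j\in\{-1,0,1\}\}$ and $L=\log(e/Q(S,\tau))$. A second theorem of Arak gives $O(L)$ generators with $M(\mathbb R\setminus[K_1(u)]_\tau)=O(L^3)$. This is the basis of [5, Theorems 4–8].

**Subset sums.** Let $\rho(a)$ be the largest atom of $S_a$ when the $X_i$ are uniform on $\{0,1\}$. Let $\Sigma(a)$ be the set of subset sums. Improving a result of Nederlof, Pawlewicz, Swennenhuis and Węgrzycki, Jain, Sah and Sawhney [9] proved that $\rho(a)\ge e^{-\alpha n}$ implies $\#\Sigma(a)\le e^{C\sqrt\alpha\,n}$. They conjectured that the exponent is linear in $\alpha$, and more precisely that it is $2\alpha n$.

### New results

**Theorem 1.** Assume one of the following:

- $\tau,\varepsilon>0$ and $p=\mathbb P(|X_1-X_2|\ge\tau/\varepsilon)>0$;
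- $\tau=\varepsilon=0$ and $p=\mathbb P(X_1\ne X_2)>0$.

Let $r\ge0$ be an integer, let $n'>0$, and suppose that
$$q=Q(S_a,\tau)\ge\Big(\frac{C(r+1)}{pn'}\Big)^{(r+1)/2}.$$
Then all but at most $n'$ of the $a_i$ lie in $[K]_\varepsilon$, where $K$ is an ellipsoidal progression of some rank $\ell\le r$ and
$$\operatorname{Vol}K\le C^{r+1}q^{-1}\Big(\frac{r+1}{pn'}\Big)^{\ell/2}.$$

Put $L=\log(e/q)$. Whenever $pn'\ge2e^2CL$, the hypothesis holds with
$$r=\Big\lfloor\frac{2L}{\log(pn'/(2CL))}\Big\rfloor,$$
since then $r+1\le2L$. So the theorem applies down to probabilities of order $e^{-cpn'}$.

For example, let $p$ be fixed and $q\ge e^{-o(n)}$, and take $n'=\sqrt{nL}$. Then all but $o(n)$ coefficients are $\varepsilon$-close to a progression of rank $o(L)$ and volume $O(q^{-1-o(1)})$.

For bounded $r$ one can pass to proper GAPs. By [14, Theorems 1.6 and 1.9], a convex progression $K$ of rank $\ell$ lies in a proper GAP of rank at most $\ell$ and volume $O_\ell(\operatorname{Vol}K)$. Thus Theorem 1 contains the discrete Nguyen–Vu bound.

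In dimension one, $Q(S,s\tau)\ge sQ(S,\tau)/2$ for $0<s\le1$. So applying Theorem 1 to each coordinate gives [5, Theorem 3], with each factor $n'^{-1/2}$ improved to $n'^{-\ell_j/2}$ when the $j$th rank $\ell_j$ is positive.

For a finite measure $M$ on $\mathbb R^d$, write
$$\psi_M(t)=\int(1-\cos2\pi t\cdot a)\,M(da),$$
and consider the condition
$$|\mathbb Ee^{2\pi it\cdot S}|\le e^{-\psi_M(t)}\qquad(t\in\mathbb R^d).\tag{2}$$
It holds for a compound Poisson vector with Lévy measure $M$. It also holds for any sum of independent vectors, with $M$ equal to half the sum of the laws of the symmetrized summands.

**Theorem 2.** Assume (2). Let $\tau\ge0$, let $r\ge0$ and $m\ge1$ be integers, and let $\beta=\beta_{r,m}(M,\tau)>0$. Then, in every dimension,
$$Q(S,\tau)\le C^{r+1}\Big(\frac1{m\sqrt\beta}+\Big(\frac{r+1}\beta\Big)^{(r+1)/2}\Big).$$
The factor $(r+1)^{(r+1)/2}$ is optimal up to $C^{r+1}$, already for $d=1$.

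The next result has no exceptional coefficients.

**Theorem 3.** For every $a\in(\mathbb R^d)^n$ there are an integer $n\times\ell$ matrix $V$ of rank $\ell$ and vectors $g_1,\dots,g_\ell\in\mathbb R^d$ such that $a_i=\sum_jV_{ij}g_j$ for all $i$, and
$$\rho(a)^{-1}\le\#\Sigma(a)\le2^\ell\det(V^TV)\le\rho(a)^{-C}.$$

In particular, $\rho(a)\ge e^{-\alpha n}$ implies $\#\Sigma(a)\le e^{C\alpha n}$. We do not obtain the conjectured value $C=2$.

**Theorem 4.** Assume (2) and $Q(S,\tau)>0$, and put $L=\log(e/Q(S,\tau))$. There are $m\le3L+O_d(1)$ vectors $u_1,\dots,u_m$ with
$$M(\mathbb R^d\setminus[K_1(u)]_\tau)\le2L.$$
Likewise, with $\tau,\varepsilon,p$ as in Theorem 1 and $L=\log(e/q)$, all but $4L/p$ of the $a_i$ lie in such a set $[K_1(u)]_\varepsilon$.

This replaces the exponent $3$ in [5, Theorems 4–8] by $1$. The order $L$ is optimal: an atomless Lévy measure of mass $L$ gives $Q(S,0)\ge e^{-L}$ and assigns no mass to any finite set.

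The method also removes the logarithm from the distance in the continuous Nguyen–Vu theorem. We do not address their additional conclusion on the form of the generators.

**Corollary 5.** Fix $d$ and $A,\alpha,p_0>0$. Suppose that $\mathbb P(|X_1-X_2|\ge1)\ge p_0$, $\tau>0$, $q\ge n^{-A}$, $n^\alpha\le n'\le n$, and $n$ is large. Then all but $n'$ of the $a_i$ are within $\tau/\sqrt{n'}$ of a proper GAP of rank $d\le\ell=O(1)$ and volume $O(q^{-1}n'^{(d-\ell)/2})$.

### Method

Section 3 shows that a smoothed concentration function is approximately the reciprocal of a minimal determinant. This uses Ginibre's correlation inequality, the weak polynomial Freiman–Ruzsa theorem, and a reverse Minkowski inequality.

Section 4 shows that the vectors whose addition barely changes this determinant all lie near one ellipsoidal progression. Section 5 constructs a list for which most of $M$ has that property. Its first step is a form of Halász's averaging over frequencies [8], which is also used in [11].

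## 2. Tools

### 2.1. A Gibbs measure on frequencies

Let $\xi_M$ be the symmetric compound Poisson vector with $\mathbb Ee^{2\pi it\cdot\xi_M}=e^{-\psi_M(t)}$. For $\tau>0$, put
$$Z_\tau(M)=\mathbb Ee^{-\pi|\xi_M|^2/\tau^2}=\tau^d\int e^{-\psi_M(t)-\pi\tau^2|t|^2}\,dt.\tag{3}$$
This is nondecreasing in $\tau$. Let $Z_0(M)$ be its limit as $\tau\to0$.

Write $Z=Z_1$. Let $\langle\cdot\rangle_M$ denote the mean under the probability measure
$$\nu_M(dt)=Z(M)^{-1}e^{-\psi_M(t)-\pi|t|^2}\,dt.$$
Define
$$Y(M)=-\log Z(M),\qquad\kappa_M(a)=\langle1-\cos2\pi t\cdot a\rangle_M,\qquad\mathcal E(M)=\langle\psi_M\rangle_M=\int\kappa_M\,dM.$$

We have $1/Z(M)=\langle e^{\psi_M}\rangle_M$ and $Z(M+M')/Z(M)=\langle e^{-\psi_{M'}}\rangle_M$. Jensen's inequality therefore gives
$$0\le\mathcal E(M)\le Y(M),\qquad Y(M)\le Y(M+M')\le Y(M)+\int\kappa_M\,dM'.\tag{4}$$

Let $\mathcal P$ be the class of functions $\int\cos(2\pi t\cdot u)\,\mu(du)$ with $\mu$ a finite positive measure. It is closed under products. It contains every $e^{-\psi_M}$ and every centred Gaussian function, including degenerate ones.

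**Lemma 6 (Ginibre [4]).** If $f,g\in\mathcal P$, then $\langle fg\rangle_M\ge\langle f\rangle_M\langle g\rangle_M$.

*Proof.* Let $t,t'$ be independent with density $e^{-\pi|t|^2}$, and put $\phi(t)=\int\cos(2\pi t\cdot a)\,M(da)$. The covariance of $f$ and $g$ is a positive multiple of
$$\mathbb E\,(f(t)-f(t'))(g(t)-g(t'))\,e^{\phi(t)+\phi(t')}.$$
Expanding the exponential writes this as an absolutely convergent positive mixture of terms
$$\mathbb E\prod_{j=1}^k(\cos2\pi t\cdot u_j\pm\cos2\pi t'\cdot u_j).$$
Write $t=x-y$ and $t'=x+y$, so that $x,y$ are i.i.d. Each factor equals $2\cos(2\pi x\cdot u_j)\cos(2\pi y\cdot u_j)$ or $2\sin(2\pi x\cdot u_j)\sin(2\pi y\cdot u_j)$. Each term is thus of the form $2^k\,\mathbb E\,G(x)G(y)\ge0$. ∎

Taking $g=e^{-\psi_{M'}}$ gives
$$\langle f\rangle_{M+M'}\ge\langle f\rangle_M\ge\langle f\rangle_0\quad(f\in\mathcal P),\qquad\kappa_{M+M'}\le\kappa_M.\tag{5}$$
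In particular $\langle\cos2\pi st\cdot u\rangle_M\ge e^{-\pi s^2|u|^2}$. Letting $s\to0$ gives
$$\langle(t\cdot u)^2\rangle_M\le|u|^2/(2\pi).\tag{6}$$

### 2.2. Lattices

The determinant of a lattice is its covolume in its span, and $\det\{0\}=1$. Every sublattice of $\mathbb Z^k$ has determinant at least $1$. We use the standard inequality
$$\det(\Lambda_1\cap\Lambda_2)\det(\Lambda_1+\Lambda_2)\le\det\Lambda_1\det\Lambda_2\tag{7}$$
for sublattices of a Euclidean lattice.

A lattice is *stable* if it has determinant $1$ and all its sublattices have determinant at least $1$. We quote two deep results.

**Fact A** (Gowers, Green, Manners and Tao [7, Theorem 1.3]). If $\mathcal A\subset\mathbb Z^k$ is finite and $\#(\mathcal A+\mathcal A)\le e^R\#\mathcal A$ with $R\ge1$, then some subset of size at least $e^{-CR}\#\mathcal A$ spans a linear subspace of dimension at most $CR$.

**Fact B.** A stable lattice of rank $n$ has covering radius at most $C\sqrt n$.

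Regev and Stephens-Davidowitz [12, Theorem 6.7] bound this radius by $CL_n\sqrt n$, where $L_n$ is the largest isotropic constant of a symmetric convex body of dimension at most $n$. Klartag and Lehec [10] proved $L_n\le C$. Together these give Fact B.

Put $\Theta(\Lambda)=\sum_{x\in\Lambda}e^{-\pi|x|^2}$. The following deduction uses standard arguments from [12].

**Lemma 7.** Every lattice $\Lambda$ of rank $n$ has a primitive sublattice $\Lambda'$, possibly zero, with $\det\Lambda'\le C^n/\Theta(\Lambda)$.

*Proof.* Suppose first that $\Lambda$ is stable. Its Voronoi cell $\mathcal V$ is symmetric and has volume $1$. By symmetry and Fact B,
$$1=\sum_{x\in\Lambda}\int_{\mathcal V}e^{-\pi|x+y|^2}dy\ge\Theta(\Lambda)\int_{\mathcal V}e^{-\pi|y|^2}dy\ge C^{-n}\Theta(\Lambda).$$
Monotonicity for $\alpha\ge1$ and Poisson summation for $\alpha<1$ then give $\Theta(\alpha\Lambda)\le C^n\max(1,\alpha^{-n})$.

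In general, take the canonical filtration $0=\Lambda_0\subset\dots\subset\Lambda_s=\Lambda$ by primitive sublattices [12, §2]. Each quotient $\Lambda_i/\Lambda_{i-1}$ is $\alpha_i$ times a stable lattice of rank $n_i$, and $\alpha_1<\dots<\alpha_s$. By [12, Lemma 2.3],
$$\Theta(\Lambda)\le\prod_i\Theta(\Lambda_i/\Lambda_{i-1})\le C^n\prod_{\alpha_i<1}\alpha_i^{-n_i}=\frac{C^n}{\det\Lambda_j},$$
where $j$ is the number of indices with $\alpha_i<1$. ∎

## 3. A determinant formula

To a list $b=(b_1,\dots,b_k)$ in $\mathbb R^d$, associate the measure $M_b=\frac1{2\pi}\sum_i\delta_{b_i}$. We write $\psi_b$, $\kappa_b$, $Y(b)$ and so on for the corresponding quantities.

Let $B$ be the $k\times d$ matrix with rows $b_i$, and let $\|x\|=\operatorname{dist}(x,\mathbb Z)$. Since $8\|x\|^2\le1-\cos2\pi x\le2\pi^2\|x\|^2$,
$$\operatorname{dist}(Bt,\mathbb Z^k)^2\le\psi_b(t)\le\pi\operatorname{dist}(Bt,\mathbb Z^k)^2.\tag{8}$$

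Let $W\subset\mathbb R^k$ be a rational subspace and let $\Pi$ be the orthogonal projection onto $W^\perp$. Let the columns of $V$ be a basis of $\Gamma=W\cap\mathbb Z^k$. Define
$$G=\begin{pmatrix}V^TV&V^TB\\B^TV&I+B^TB\end{pmatrix},\qquad\Delta_b(W)=(\det G)^{1/2}.\tag{9}$$
The two Schur complements give
$$\Delta_b(W)=\det\Gamma\cdot\det(I+B^T\Pi B)^{1/2}=\det(I+B^TB)^{1/2}\cdot{\det}_B\Gamma.\tag{10}$$
Here $\det_B$ is the determinant for the Euclidean norm
$$|z|_B^2=z^T(I+BB^T)^{-1}z=\min_t\big(|Bt-z|^2+|t|^2\big).\tag{11}$$

Put
$$f_b(W)=\log\Delta_b(W)+\dim W,\qquad F(b)=\min_Wf_b(W).$$
The minimum exists because only finitely many $\Gamma$ have determinant below a given bound. By (7) and the second formula in (10),
$$f_b(W_1\cap W_2)+f_b(W_1+W_2)\le f_b(W_1)+f_b(W_2).\tag{12}$$

**Proposition 8.** For every list $b$,
$$Y(b)\le F(b)\le Y(b)+C(1+\mathcal E(b)).$$

*Proof of the lower bound.* Fix $W$ of dimension $\ell$. Some projection onto $\ell$ coordinates is injective on $W$, so $\Theta(\Gamma)\le\Theta(\mathbb Z)^\ell\le1.1^\ell$.

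For $x\in W$, Poisson summation gives $\sum_{z\in\Gamma}e^{-\pi|x-z|^2}\le\Theta(\Gamma)$. Hence
$$e^{-\pi\operatorname{dist}(x,\Gamma)^2}\ge1.1^{-\ell}\sum_{z\in\Gamma}e^{-2\pi|x-z|^2}=\frac{(1.1\sqrt2)^{-\ell}}{\det\Gamma}\sum_{w\in\Gamma^*}e^{-\pi|w|^2/2}\cos2\pi w\cdot x.$$
By (8),
$$Z(b)\ge\int e^{-\pi\operatorname{dist}((I-\Pi)Bt,\,\Gamma)^2}\,e^{-\pi|\Pi Bt|^2-\pi|t|^2}\,dt.$$
Insert the preceding bound. Every cosine has a positive integral against a centred Gaussian. Keeping only $w=0$ gives $Z(b)\ge e^{-\ell}/\Delta_b(W)$.

*Proof of the upper bound.* Write $\mathcal E=\mathcal E(b)$ and $R=1+\mathcal E$.

**Step 1: the effective dimension is $O(\mathcal E)$.** Put
$$T=(I+B^TB)^{-1},\qquad J=BTB^T,\qquad D=\operatorname{tr}J.$$
Then $0\preceq J\preceq I$ and $\|BT\|_{HS}^2\le D$. Let $s(t)=(\sin2\pi t\cdot b_i)_{i\le k}$, so that $\nabla\psi_b=B^Ts$ and $|s|^2\le4\pi\psi_b$.

Integrating the divergence of the vector field $TB^Ts(t)$ by parts against $\nu_b$ gives
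$$2\pi\sum_iJ_{ii}(1-\kappa_b(b_i))=\langle s^TJs\rangle_b+2\pi\langle s\cdot BTt\rangle_b.$$
The left side is at least $2\pi(D-2\pi\mathcal E)$. By Cauchy–Schwarz and (6), the right side is at most $4\pi\mathcal E+2\pi\sqrt{2\mathcal ED}$. Since $\sqrt{2\mathcal ED}\le\mathcal E+D/2$, we get $D\le19\mathcal E$.

**Step 2: reduction to $d\le38R$.** We have $D=\sum_j\sigma_j^2/(1+\sigma_j^2)$, where $\sigma_j$ are the singular values of $B$. Let $H$ be spanned by the right singular vectors with $\sigma_j\ge1$, and let $P$ be the orthogonal projection onto $H$. Then
$$\dim H\le2D,\qquad\operatorname{tr}\big(B(I-P)B^T\big)\le2D.$$
Regard $\bar b=(Pb_i)_i$ as a list in $H$. It has three properties.

- $Y(\bar b)\le Y(b)$, by the first formula in (3).
- $\mathcal E(\bar b)\le\mathcal E$. Indeed, by Lemma 6, reweighting $\nu_b$ by $e^{-\lambda|t-Pt|^2}$ does not increase the mean of $\psi_b$. As $\lambda\to\infty$, the reweighted probability measure converges weakly to $\nu_{\bar b}$ on $H$.
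- $F(b)\le F(\bar b)+D$. This follows from $\det(I+B^T\Pi B)=\det(I+\Pi BB^T\Pi)$ and the inequality $\det(I+X+X')\le\det(I+X)e^{\operatorname{tr}X'}$ for positive semidefinite $X,X'$.

If $H=0$, then $F(\bar b)=0$ and we are done. Otherwise replace $b$ by $\bar b$. It remains to prove $F(b)\le Y(b)+CR$ when $\mathcal E(b)\le R$ and $d\le38R$.

**Step 3: many frequencies are close to integers on every $b_i$.** Take a nonzero smooth even bump function $\ge0$ on $\mathbb R/\mathbb Z$, supported in $\|x\|<1/20$. Let $h$ be its convolution square, normalized so that $h(0)=1$. Then:

- $0\le h\le1$, and $h$ vanishes for $\|x\|\ge1/10$;
- the Fourier coefficients of $h$ are nonnegative;
- $1-h(x)\le C(1-\cos2\pi x)$.

Cosines have positive mean by (5). Therefore
$$\langle h(t\cdot b_i)\rangle_b\ge\max\{\hat h(0),\,1-C\kappa_b(b_i)\}\ge e^{-C'\kappa_b(b_i)}.$$
Let $w(t)=e^{-\psi_b(t)}e^{-\pi|t|^2}\prod_ih(t\cdot b_i)$. All factors lie in $\mathcal P$. By Lemma 6, Jensen's inequality and (5),
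$$\langle w\rangle_b\ge e^{-R}\,2^{-d/2}e^{-CR}\ge2e^{-C_1R}$$
for an absolute constant $C_1\ge1$. Since $w\le1$, the set $\{w\ge e^{-C_1R}\}$ has $\nu_b$-measure at least $e^{-C_1R}$.

For $1\le j\le4$, define
$$\Omega_j=\big\{t:\ \max_i\|t\cdot b_i\|\le j/10,\ \ \psi_b(t)+\pi|t|^2\le j^2C_1R\big\}.$$
The set $\Omega_1$ contains $\{w\ge e^{-C_1R}\}$. The formula for the density of $\nu_b$ now gives
$$\operatorname{vol}\Omega_1\ge e^{-C_1R}Z(b),\qquad\operatorname{vol}\Omega_4\le e^{16C_1R}Z(b).\tag{13}$$

**Step 4: a set of small doubling in $\mathbb Z^k$.** The function $(\psi_b(t)+\pi|t|^2)^{1/2}$ is even and subadditive, because $1-\cos2x=2\sin^2x$ and $|\sin|$ is subadditive. So $\Omega_i\pm\Omega_j\subset\Omega_{i+j}$.

For $t\in\Omega_4$, let $z(t)$ be the integer vector nearest to $Bt$. Since $4/10<1/2$,
$$z(t\pm t')=z(t)\pm z(t')\qquad(t\in\Omega_i,\ t'\in\Omega_j,\ i+j\le4).$$
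Put $\mathcal A=z(\Omega_1)$, a finite set, and $U=\{t\in\Omega_2:z(t)=0\}$.

Each fibre of $z$ in $\Omega_1$ lies in a translate of $U$. Over each point of $\mathcal A+\mathcal A$, the fibre of $z$ in $\Omega_4$ contains a translate of $U$. Hence
$$\operatorname{vol}\Omega_1\le\#\mathcal A\cdot\operatorname{vol}U,\qquad\#(\mathcal A+\mathcal A)\cdot\operatorname{vol}U\le\operatorname{vol}\Omega_4.$$
By (13), $\#(\mathcal A+\mathcal A)\le e^{17C_1R}\#\mathcal A$.

By (8), $|Bt|^2+|t|^2\le4C_1R$ on $U$. Comparison with a Gaussian integral gives $\operatorname{vol}U\le e^{CR}\det(I+B^TB)^{-1/2}$. Thus
$$\#\mathcal A\ge e^{-CR}Z(b)\det(I+B^TB)^{1/2}.$$
Also, (8) and (11) give $|z|_B^2\le C_1R$ for every $z\in\mathcal A$.

**Step 5: a dense sublattice.** By Fact A, some rational subspace $W_1$ of dimension at most $CR$ contains at least $e^{-CR}\#\mathcal A$ points of $\mathcal A$. In the norm $|\cdot|_B$ we therefore have
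$$\Theta(W_1\cap\mathbb Z^k)\ge e^{-CR}Z(b)\det(I+B^TB)^{1/2}.$$
Lemma 7 and (10) give a rational subspace $W\subset W_1$ with $\Delta_b(W)\le e^{CR}/Z(b)$. As $\dim W\le CR$, we obtain $f_b(W)\le Y(b)+CR$. ∎

## 4. From the determinant to a progression

Write $(b,a)$ for the list $b$ with $a$ appended.

**Proposition 9.** Let $b$ have length $k$, let $0<\eta\le1/64$, and let $A\subset\mathbb R^d$. Suppose that $F(b,a)\le F(b)+\eta$ for every $a\in A$. Then $A\subset[K]_1$ for an ellipsoidal progression $K$ of some rank $\ell$ with
$$\operatorname{Vol}K\le(C\eta)^{\ell/2}e^{F(b)+k\eta}.$$

*Proof.* **Step 1: a common subspace.** Call $W$ *almost optimal* if $f_b(W)\le F(b)+\eta$. For such $W$ and any rational $W'$, (12) gives
$$f_b(W\cap W')\le f_b(W')+\eta.$$
Start with a minimizer of $f_b$. Intersect it with almost optimal subspaces for as long as this lowers the dimension. After at most $k$ steps we reach a subspace $W_0$ that lies in every almost optimal subspace and satisfies
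$$\Delta_b(W_0)\le e^{f_b(W_0)}\le e^{F(b)+k\eta}.\tag{14}$$
Put $\Gamma_0=W_0\cap\mathbb Z^k$ and $\varrho=2\sqrt\eta\le1/4$. Let $\Pi_0$ be the orthogonal projection onto $W_0^\perp$.

**Step 2: short representations.** Fix $a\in A$. Let $W'\subset\mathbb R^{k+1}$ minimize $f_{(b,a)}$, and let $W$ be its projection to the first $k$ coordinates.

If $e_{k+1}\in W'$, then (10) gives $F(b,a)=f_b(W)+1\ge F(b)+1$, contrary to the hypothesis. So the projection is injective on $W'$.

Take a basis matrix of $W'\cap\mathbb Z^{k+1}$. Let $V$ be its first $k$ rows and $v^T$ its last row. The columns of $V$ generate a sublattice of finite index $\iota$ in $W\cap\mathbb Z^k$.

Form $G$ from this $V$ as in (9), so that $\det G=\iota^2\Delta_b(W)^2$, and put $u=(v,a)$. The matrix (9) for $(b,a)$ and $W'$ is $G+uu^T$. Hence
$$F(b)+\eta\ge F(b,a)=f_b(W)+\log\iota+\tfrac12\log(1+u^TG^{-1}u).$$
It follows that $W$ is almost optimal, that $\iota=1$, and that $u^TG^{-1}u\le e^{2\eta}-1\le\varrho^2$.

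Write $G^{-1}u=(\alpha,y)$ and put $x=V\alpha+By$. Then
$$V^Tx=v,\qquad B^Tx+y=a,\qquad|x|^2+|y|^2=u^TG^{-1}u\le\varrho^2.$$
So $x$ has integer inner product with every vector of $W\cap\mathbb Z^k\supset\Gamma_0$. Its projection $x_0$ onto $W_0$ therefore lies in the dual lattice $\Gamma_0^*$. We have shown that
$$a=B^Tx_0+B^T\Pi_0x+y,\qquad x_0\in\Gamma_0^*,\quad|x_0|,|x|,|y|\le\varrho.\tag{15}$$

**Step 3: the first term of (15).** Let $\Lambda_1$ be the intersection of $\Gamma_0^*$ with the span of its vectors of length at most $\varrho$. Let $m$ be its rank. Gram–Schmidt rounding shows that its covering radius is at most $\varrho\sqrt m/2$.

The dual of $\Gamma_0^*/\Lambda_1$ is a sublattice of $\mathbb Z^k$, so $\det(\Gamma_0^*/\Lambda_1)\le1$. Hence $\det\Lambda_1\ge1/\det\Gamma_0$.

The unit ball of $\mathbb R^m$ has volume at most $(C/m)^{m/2}$. Comparing volumes of Voronoi cells gives
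$$\#\{x_0\in\Lambda_1:|x_0|\le3\varrho\}\le(C\varrho)^m\det\Gamma_0.\tag{16}$$
This also holds when $m=0$.

**Step 4: the second term of (15).** Let $\sigma_1\ge\sigma_2\ge\cdots$ be the nonzero singular values of $B^T\Pi_0$, with left singular vectors $w_j\in\mathbb R^d$. Then $B^T\Pi_0x=\sum_jc_jw_j$ with $\sum_jc_j^2/\sigma_j^2\le\varrho^2$.

Let $s$ be the number of $j$ with $\varrho\sigma_j>1/4$. The part of the sum with $j>s$ has length at most $1/4$. On $\mathbb R^s$ define
$$|c|_*^2=\sum_{j\le s}\frac{c_j^2}{(\varrho\sigma_j)^2},$$
so that $|c|_*\le4|c|$.

Round $(c_1,\dots,c_s)$ to a nearest point $c'$ of $\Lambda_2=(2\sqrt s)^{-1}\mathbb Z^s$, where $\Lambda_2=0$ if $s=0$. The error is at most $1/4$, and $|c'|_*\le2$.

The rounding cubes of the points of $\Lambda_2$ with $|c'|_*\le3$ lie in $\{|c|_*\le4\}$. Comparing volumes gives
$$\#\{c'\in\Lambda_2:|c'|_*\le3\}\le(C\varrho)^s\prod_{j\le s}\sigma_j.\tag{17}$$

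**Step 5: the progression.** Put
$$K=\Big\{B^Tx_0+\sum_{j\le s}c_j'w_j:\ (x_0,c')\in\Lambda_1\oplus\Lambda_2,\ \ |x_0|^2/\varrho^2+|c'|_*^2\le5\Big\}.$$
This is an ellipsoidal progression of rank $\ell=m+s$, and it does not depend on $a$. By (15), every $a\in A$ is within $3/4$ of it. By (16), (17) and (10), $\operatorname{Vol}K\le(C\varrho)^\ell\Delta_b(W_0)$. Now apply (14). ∎

## 5. The structure theorem

The next lemma handles the case $\tau=0$.

**Lemma 10.** Let $P\subset\mathbb Z^\ell$ be finite, let $g_j:\mathbb R^\ell\to\mathbb R^d$ be linear, and let $\tau_j\to0$. If $M(\mathbb R^d\setminus[g_jP]_{\tau_j})\le N$ for all $j$, then $M(\mathbb R^d\setminus gP)\le N$ for some linear $g$.

*Proof.* Pass to a subsequence along which, for each $v\in P$, the sequence $g_jv$ either converges or tends to infinity. The maps $g_j$ converge on the span of the points of the first kind. Let $g$ be any linear extension of the limit. A point outside $gP$ is outside $[g_jP]_{\tau_j}$ for all large $j$. Fatou's lemma finishes the proof. ∎

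**Theorem 11.** There is an absolute constant $C_0\ge1$ with the following property. Let $M$ be a finite measure on $\mathbb R^d$, let $\tau\ge0$ and $N>0$, and let $R\ge1$ be an integer. Suppose that
$$(C_0R/N)^{R/2}\le q\le eZ_\tau(M).$$
Then there is an ellipsoidal progression $K$ of rank $\ell<R$ with
$$M(\mathbb R^d\setminus[K]_\tau)\le N,\qquad\operatorname{Vol}K\le C_0^R\,q^{-1}(R/N)^{\ell/2}.$$

*Proof.* First let $\tau>0$, and rescale so that $\tau=1$. All other constants below are independent of $C_0$, which is taken sufficiently large. Put
$$\Phi(x)=\log(1/q)+\tfrac R2\log(x/N).$$
By hypothesis $\Phi(x)\le\frac R2\log(x/(C_0R))$. Hence
$$\Phi(x)\ge-2R\quad\Longrightarrow\quad x\ge e^{-4}C_0R.\tag{18}$$

**Step 1: the set to be covered.** Choose $\lambda\in(0,1]$ minimizing $Y(\lambda M)-\frac R2\log\lambda$. A minimizer exists because this function tends to $+\infty$ at $0$.

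At the minimizer the derivative is at most $0$. Also $\lambda\frac{d}{d\lambda}Y(\lambda M)=\mathcal E(\lambda M)$. This, together with comparison with $\lambda=1$, gives
$$\mathcal E(\lambda M)\le R/2,\qquad0\le Y(\lambda M)\le\Phi(\lambda N)+1.$$
By (18), $\lambda N\ge1$. Put $k_0=\lceil\lambda N\rceil\le2\lambda N$ and
$$A=\{a:\kappa_{\lambda M}(a)\le R/(\lambda N)\}.$$
Then $0\in A$, and Markov's inequality gives $M(\mathbb R^d\setminus A)\le N$.

By (4), every list $b$ of $k_0$ elements of $A$ satisfies
$$Y(b)\le Y(\lambda M+M_b)\le Y(\lambda M)+R/\pi\le\Phi(k_0)+2R.\tag{19}$$

**Step 2: a list for which $\kappa_b$ is small on all of $A$.** Start with the empty list $b^{(0)}$. For $j=1,\dots,k_0$, form $b^{(j)}$ from $b^{(j-1)}$ as follows. If appending some $a\in A$ increases $Y$ by more than $R/j$, append such an $a$. Otherwise append $0$ and call $j$ *quiet*.

Let $k$ be the last quiet index, or $k=1$ if there is none. For $j\ge2$ we have $R/j\ge\frac R2\log\frac j{j-1}$. Summing over $k<j\le k_0$ and using (19), we see that $b=b^{(k)}$ satisfies
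$$0\le Y(b)\le\Phi(k)+2R.\tag{20}$$
By (18), $k\ge e^{-4}C_0R>1$. So $k$ is indeed quiet.

Appending $0$ does not change $\psi$. Hence $Y(b,a)-Y(b)\le R/k$ for all $a\in A$. Since $e^{-x}\le1-x/2$ on $[0,1]$,
$$Y(b,a)-Y(b)=-\log\big\langle e^{-(1-\cos2\pi t\cdot a)/(2\pi)}\big\rangle_b\ge\frac{\kappa_b(a)}{4\pi}.$$
Thus
$$\kappa_b(a)\le4\pi R/k\qquad(a\in A).\tag{21}$$

**Step 3: a list to which Proposition 9 applies.** Let $b'$ extend $b$ by at most $k$ elements of $A$. All entries of $b'$ lie in $A$. So (4), (5) and (21) give
$$\mathcal E(b')\le4R,\qquad Y(b')\le Y(b)+2R.$$
By Proposition 8, there is an absolute constant $C_2$ with
$$F(b)\ge Y(b),\qquad F(b')\le Y(b)+C_2R.\tag{22}$$

Put $\eta=C_2R/k$. This is at most $1/64$ for large $C_0$. Starting from $b$, keep appending elements of $A$ that increase $F$ by more than $\eta$. By (22), the process stops after fewer than $k$ steps.

Proposition 9 applies to the resulting list, whose length is less than $2k$. Together with (20) and (22), it gives $A\subset[K]_1$, where $K$ has some rank $\ell$ and
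$$\operatorname{Vol}K\le(C\eta)^{\ell/2}e^{Y(b)+3C_2R}\le C_3^R\,q^{-1}\Big(\frac kN\Big)^{R/2}\Big(\frac{C_3R}k\Big)^{\ell/2}.\tag{23}$$
Here $C_3\ge1$ is absolute.

**Step 4: rank and volume.** For large $C_0$ we have $C_3R/k\le1$. If $\ell\ge R$, then (23) gives
$$1\le C_3^R\,q^{-1}(C_3R/N)^{R/2}\le(C_3^3/C_0)^{R/2},$$
which is false for $C_0>C_3^3$. So $\ell<R$. As $k\le2N$, (23) now gives
$$\operatorname{Vol}K\le(2C_3^3)^{R/2}q^{-1}(R/N)^{\ell/2}.$$
This proves the theorem for $\tau>0$.

**The case $\tau=0$.** Apply the result with $\tau_j=1/j$. Pass to a subsequence along which the rank $\ell$ and the volume $m$ are constant.

Each ellipsoid defines a Euclidean norm in which nonzero integer vectors have length at least $1/m$. In a reduced basis of $\mathbb Z^\ell$ for that norm, the integer points of the ellipsoid therefore have coordinates $O_\ell(m)$. After these changes of basis, the set of integer points is constant along a further subsequence. Apply Lemma 10. ∎

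## 6. Proofs of the main results

The following reduction is a dimension-free form of [5, Lemma 1].

**Lemma 12.**

(i) Under (2), $Q(S,\tau)\le eZ_\tau(M)$ for all $\tau\ge0$.

(ii) With $\tau,\varepsilon,p$ as in Theorem 1, $Q(S_a,\tau)\le eZ_\varepsilon(M)$ for $M=\frac p2\sum_i\delta_{a_i}$.

*Proof.* For $\tau>0$ and any $S$,
$$e^{-\pi/4}Q(S,\tau)\le\sup_x\mathbb Ee^{-\pi|S-x|^2/\tau^2}\le\tau^d\int|\mathbb Ee^{2\pi it\cdot S}|\,e^{-\pi\tau^2|t|^2}\,dt.\tag{24}$$
This gives (i), the case $\tau=0$ following by a limit.

For (ii) with $\tau>0$, let $\zeta$ be $X_1-X_2$ conditioned on $|X_1-X_2|\ge\tau/\varepsilon$. The inequality $x\le e^{-(1-x^2)/2}$ and Jensen's inequality give
$$|\mathbb Ee^{2\pi it\cdot S_a}|\le e^{-\mathbb E\psi_M(\zeta t)}\le\mathbb Ee^{-\psi_M(\zeta t)}.$$
So the right side of (24) is at most $\mathbb EZ_{\tau/|\zeta|}(M)\le Z_\varepsilon(M)$. For the remaining case, let $\tau\to0$ and then $\varepsilon\to0$. ∎

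**Proof of Theorem 1.** Apply Lemma 12(ii) and Theorem 11 at scale $\varepsilon$, with $R=r+1$ and $N=pn'/2$. One can take $C=2C_0$. ∎

**Proof of Theorem 2.** Put $q=Q(S,\tau)$, $R=r+1$ and $N=\beta/2$. If $q<(C_0R/N)^{R/2}$, we are done.

Otherwise $R/N\le1$, and Theorem 11 gives a progression $K$ of rank $\ell\le r$ with $M(\mathbb R^d\setminus[K]_\tau)<\beta$. By the definition of $\beta$, $\operatorname{Vol}K>m\ge1$. Hence $\ell\ge1$, and
$$m<C_0^Rq^{-1}(2R/\beta)^{1/2}.$$
This proves the inequality.

For optimality, let $M$ be the sum of unit masses at $2R$ rationally independent reals, and let $S$ be the corresponding compound Poisson variable. Then $Q(S,0)\ge e^{-2R}$. A progression of rank at most $r$ contains at most $r$ of these reals, so $\beta_{r,m}(M,0)\ge R$ for every $m$. Letting $m\to\infty$ shows that the coefficient of $\beta^{-R/2}$ in any inequality of this form is at least $e^{-2R}R^{R/2}$. ∎

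**Proof of Theorem 3.** If $a=0$, take $\ell=0$. Otherwise $\rho=\rho(a)\le1/2$, so $L=\log(e/\rho)\le3\log(1/\rho)$.

Since $|\cos\pi x|\le e^{-(1-\cos2\pi x)/4}$, condition (2) holds with the measure $M_a$ of Section 3. By Lemma 12 and (4),
$$\mathcal E(a/\tau)\le Y(a/\tau)\le L\qquad(\tau>0).$$
Proposition 8 gives $F(a/\tau)\le CL$.

Only finitely many $W$ satisfy $\det(W\cap\mathbb Z^n)\le e^{CL}$. So one subspace $W$ is a minimizer along a sequence $\tau\to0$. By (10), the columns of the matrix with rows $a_i$ lie in $W$.

Let $V$ be a basis matrix of $W\cap\mathbb Z^n$, with rows $v_i\in\mathbb Z^\ell$. Then $a_i=g(v_i)$ for a linear map $g$, and $2^\ell\det(V^TV)\le e^{CL}$.

Every subset sum is the image under $g$ of an integer point of the zonotope $\mathcal Z=\sum_i[0,v_i]$. The maximal minors $\det V_I$ are integers. So the volume formula for zonotopes and the Cauchy–Binet formula give
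$$\operatorname{vol}\mathcal Z=\sum_I|\det V_I|\le\sum_I(\det V_I)^2=\det(V^TV).$$

Let $P\subset\mathcal Z$ be the parallelepiped spanned by $\ell$ independent rows. Its integer translates cover almost every point exactly $\operatorname{vol}P$ times. Its translates by points of $\mathcal Z$ lie in $2\mathcal Z$. Hence
$$\#\Sigma(a)\le\#(\mathcal Z\cap\mathbb Z^\ell)\le\operatorname{vol}(2\mathcal Z)\le2^\ell\det(V^TV).$$
The bound $\#\Sigma(a)\ge1/\rho$ is the pigeonhole principle. ∎

**Proof of Theorem 4.** We combine Lemma 6 with the usual dissociated-set argument (compare [15]). By Lemma 12, it suffices to treat a measure with $Z_\tau(M)\ge e^{-L}$. By scaling, and by Lemma 10 with $P=\{-1,0,1\}^m$, we may take $\tau=1$.

Let $A=\{a:\kappa_M(a)\le1/2\}$. By (4) and Markov's inequality, $M(\mathbb R^d\setminus A)\le2L$.

Choose $u_1,u_2,\ldots\in A$ with $u_{j+1}\notin[K_1(u_1,\dots,u_j)]_1$ for as long as possible. After $m$ steps, the $2^m$ subset sums are pairwise more than $1$ apart. So two independent uniform subset sums $U,U'$ satisfy
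$$\mathbb Ee^{-\pi|U-U'|^2}\le O_d(2^{-m}).$$
On the other hand, Lemma 6 gives
$$\mathbb Ee^{-\pi|U-U'|^2}=\int\prod_{j\le m}\frac{1+\cos2\pi t\cdot u_j}2\,e^{-\pi|t|^2}dt\ge Z(M)\prod_{j\le m}\Big(1-\frac{\kappa_M(u_j)}2\Big)\ge e^{-L}(3/4)^m.$$
Thus $m\le3L+O_d(1)$. When the process stops, $A\subset[K_1(u)]_1$. ∎

**Proof of Corollary 5.** Let $p=\mathbb P(|X_1-X_2|\ge1)$ and $M=\frac p2\sum_i\delta_{a_i}$. Lemma 12 gives $Z_\tau(M)\ge q/e$. Put
$$\varepsilon=\tau/\sqrt{n'},\qquad M'=M+n'\sum_{j=1}^d\delta_{2\sqrt d\,\varepsilon e_j},\qquad\tau'=\tau\sqrt{1+8\pi d}.$$
Then $\psi_{M'}(t)\le\psi_M(t)+8\pi^2d\tau^2|t|^2$. By (3), for some $c_d>0$,
$$Z_\varepsilon(M')\ge(\varepsilon/\tau')^dZ_{\tau'}(M)\ge c_d\,q\,n'^{-d/2}.$$

Apply Theorem 11 to $M'$ at scale $\varepsilon$, with $N=pn'/2$ and a fixed integer $R>d+2A/\alpha$. Its hypothesis holds for large $n$. By [14], the resulting progression lies in a proper GAP of no larger rank. If $\ell$ is the rank of this GAP, its volume is $O(q^{-1}n'^{(d-\ell)/2})$. All but $n'$ of the $a_i$ are within $\varepsilon$ of it.

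Each added atom has mass greater than $N$. So the GAP contains a point within $\varepsilon$ of each $2\sqrt d\,\varepsilon e_j$. These $d$ points are linearly independent, since the matrix of errors has norm at most $\sqrt d\,\varepsilon$. Hence $\ell\ge d$. ∎
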